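\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notn}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{exmp}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warn}[theorem]{Warning}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\vol}{vol}
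\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ev}{ev}

\title{Frobenius twists and rational fibrations of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(X\) be a very general complex hypersurface of degree \(d\) and dimension \(n\), and put \(\delta=d-4\sqrt d-4\log n\). We prove that every rational fibration of \(X\) of relative dimension \(k<\delta-2\) has fibers of general type, with canonical volume at least \(\delta(\delta-k-2)^k\). Linear projections show that \(\delta\) cannot be taken larger than \(d\). This gives an asymptotically sharp form of the dimension bound conjectured by Pukhlikov for rationally connected fibrations, extends it to Calabi--Yau fibrations, and shows that the fibering genus of \(X\) is asymptotic to \(d^2/2\), whenever \(d/\log n\to\infty\).
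\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix integers \(n\geq2\) and \(d\geq3\), and let \(X\subseteq\PP^{n+1}_{\CC}\) be a hypersurface of degree \(d\). We assume that \(X\) is \emph{very general}, by which we mean that it has an equation whose coefficients are algebraically independent over \(\mathbb Q\). We will study how simple the fibers of a rational map out of \(X\) can be.

\begin{defn}
A \emph{rational fibration of relative dimension \(k\)} on \(X\) is a dominant rational map \(X\dashrightarrow B\) whose general fiber is irreducible of dimension \(k\geq1\). By its \emph{fiber} we mean a smooth projective model \(Y\) of the general fiber. The \emph{canonical volume} of \(Y\) is
\[\vol(Y):=\limsup_{m\to\infty}\frac{h^0(Y,mK_Y)}{m^k/k!}.\]
It is positive exactly when \(Y\) is of general type.
\end{defn}

\begin{exmp}\label{linear}
For \(1\leq k\leq n\), a general linear projection \(X\dashrightarrow\PP^{n-k}\) is a rational fibration whose fiber is a smooth hypersurface of degree \(d\) in \(\PP^{k+1}\). This fiber is Fano if \(k>d-2\) and has trivial canonical bundle if \(k=d-2\). If \(k<d-2\), it is of general type, with volume \(d(d-k-2)^k\).
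\end{exmp}

When \(d>n+2\), adjunction makes every fiber of general type. When \(d\leq n+1\), the variety \(X\) is covered by lines, and adjunction gives no positivity at all. Our main result is that, even then, no rational fibration does much better than a linear projection. Below, \(\log\) is the natural logarithm.

\begin{theorem}\label{main}
Let \(X\subseteq\PP^{n+1}_{\CC}\) be a very general hypersurface of degree \(d\), and put
\[\delta:=d-4\sqrt d-4\log n.\]
Let \(Y\) be the fiber of a rational fibration of relative dimension \(k<\delta-2\) on \(X\). Then \(Y\) is of general type, and
\[\vol(Y)\geq\delta(\delta-k-2)^k.\]
\end{theorem}

\begin{remark}
A more precise bound is given in Theorem~\ref{precise}. It shows, for instance, that if \(d=100\) and \(n\leq2\cdot10^{12}\), then all fibers of dimension at most \(4\) are of general type.
\end{remark}

We describe two consequences before turning to the proof.

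\subsection{Rationally connected and Calabi--Yau fibrations}

Suppose that \(X\) is Fano, of index \(\iota=n+2-d\). The following conjecture says that Example~\ref{linear} is extremal among rationally connected fibrations.

\begin{conj}[Pukhlikov, Conjecture 1 of \cite{pukhlikov}]\label{pukh}
On a smooth hypersurface in \(\PP^{n+1}_{\CC}\) of degree \(\lfloor(n+5)/2\rfloor\leq d\leq n\), a rational fibration with rationally connected fiber has \(\dim B\leq\iota-1\), or equivalently \(k\geq d-1\). Equality holds only for linear projections.
\end{conj}

For very general \(X\), Theorem~\ref{main} gives this lower bound on \(k\) up to an error of lower order. It does so for a larger class of fibers, and down to degrees logarithmic in \(n\).

\begin{cor}\label{cordim}
If a rational fibration \(X\dashrightarrow B\) has a fiber which is not of general type, then
\[k\geq d-2-4\sqrt d-4\log n,\qquad\text{that is,}\qquad \dim B\leq\iota+4\sqrt d+4\log n.\]
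In particular, for \(d\leq n+1\) and \(d/\log n\to\infty\), the least relative dimension of a rational fibration of \(X\) with rationally connected fiber is \((1-o(1))d\). The same holds for fibers of Kodaira dimension zero.
\end{cor}

\begin{warn}
We do not prove Conjecture~\ref{pukh} in its exact form. Our bound has an error term, it does not apply to every smooth hypersurface, and it does not classify the extremal fibrations.
\end{warn}

\subsubsection{Relation to birational rigidity}

The method of maximal singularities gives exact answers in small index. Smooth hypersurfaces of index one and dimension at least three are birationally superrigid; see de Fernex \cite{defernex}, and Koll\'ar \cite{bourbaki} for the history. Pukhlikov \cite{pukhlikov} proved Conjecture~\ref{pukh} for general hypersurfaces of index two and large dimension. In Corollary~\ref{cordim}, the index may be as large as \(n-O(\log n)\).

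\subsubsection{Relation to work of Koll\'ar, Fiammengo, and Chen--Church--Ji--Stapleton}

For large index, the earlier results that we know of concern \(k=1\), and require \(d\) to grow linearly with \(n\). For \(n\geq3\), Koll\'ar \cite{kollar} showed that \(X\) is not ruled if \(d\geq2\lceil(n+3)/3\rceil\), and is not birational to a conic bundle if \(d\geq3\lceil(n+3)/4\rceil\). Fiammengo \cite{fiammengo} recently replaced \(n+3\) by \(n+2\) in both bounds. Chen--Church--Ji--Stapleton \cite{ccjs} excluded fibrations in curves of genus one for \(d\geq5\lceil(n+3)/6\rceil\). These bounds are better than ours for small \(n\). For large \(n\), Theorem~\ref{main} handles any fixed \(k\) as soon as \(d\geq(4+o(1))\log n\).

\begin{remark}
Stable irrationality is known in still lower degrees, by Schreieder \cite{schreieder}, Hotchkiss \cite{hotchkiss} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{bbpz}. It does not bound \(k\), since there are stably irrational conic bundles.
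\end{remark}

\subsection{The fibering genus}

The \emph{fibering genus} of \(X\) is the least genus of the fiber of a rational fibration of relative dimension one. Chen--Church--Ji--Stapleton \cite{ccjs} proved that it is at least \(\frac15\sqrt{n+2}-1\) when \(n\geq3\) and \(d\geq n+2-\frac14\sqrt{n+2}\). They also record the lower bound \(2(d-n)-3\) for \(d\geq n+2\), and expect it to be far from the truth. Theorem~\ref{main} and Example~\ref{linear} determine the asymptotic behavior.

\begin{cor}\label{corgenus}
If \(\delta>3\), the fibering genus \(g\) of \(X\) satisfies
\[\tfrac12(\delta-1)(\delta-2)\leq g\leq\tfrac12(d-1)(d-2).\]
Thus \(g\sim d^2/2\) as \(d/\log n\to\infty\). More generally, for fixed \(k\leq n\), the least volume of a \(k\)-dimensional fiber is asymptotic to \(d^{k+1}\).
\end{cor}

For example, when \(d=n+1\) or \(d=n+2\), this replaces a lower bound of order \(\sqrt n\) by the asymptotic value \(n^2/2\).

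\subsection{The method}

Following Koll\'ar \cite{kollar}, we specialize to an inseparable cover in positive characteristic. His cover has one inseparable variable. We work in characteristic two and make almost all of the variables inseparable, using a hypersurface
\[X_0=\{P(x_1,\dots,x_s,y_1^q,\dots,y_r^q)=0\},\]
where \(s=O(\log n)\) and \(q\) is a power of \(2\) of size about \(\sqrt d\). Thus the affine cone over \(X_0\) is an iterated Frobenius twist, relative to \(\mathbb A^r\), of the hypersurface \(\{P=0\}\). We never resolve the singularities of \(X_0\). The proof has three steps.
\begin{enumerate}
\item For general \(P\), the Cartier operator of \(X_0\) satisfies the same subadditivity inclusion as that of a smooth variety. This follows from a one-line identity in characteristic two.
\item The cone over \(X_0\) carries a differential operator of degree \(-(q-1)r\). Together with subadditivity, it produces pluricanonical forms on the generic fiber of every fibration of \(X_0\). That fiber may be geometrically non-reduced.
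\item These forms lift to characteristic zero after a fixed twist. Here we combine Bhatt's vanishing theorem \cite{bhatt} with the induction from Siu's proof of the invariance of plurigenera \cite{siu}.
\end{enumerate}
The term \(\log n\) in \(\delta\) comes from \(s\), and the term \(\sqrt d\) comes from \(q+d/q\).

\begin{question}
Does Theorem~\ref{main} hold with \(\delta=d-c\) for an absolute constant \(c\)?
\end{question}

\subsection{Organization of this paper}

Section~\ref{recollections} collects standard facts about the Cartier operator. The three steps above are carried out in Sections~\ref{mildsec}, \ref{chartwosec} and \ref{liftsec}. We combine them in Section~\ref{finalsec}.

\section{Recollections on Cartier operators and test modules}\label{recollections}

This section contains no new results; its purpose is to fix the exact statements that we use. From now on \(\kappa=\overline{\mathbb F}_2\), and all varieties are integral.

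\subsection{The parameter test module}

Let \(L/\kappa\) be a finitely generated field of transcendence degree \(n\), and put \(\omega_L=\Omega^n_{L/\kappa}\). The \emph{Cartier operator} is an additive surjection \(C:\omega_L\to\omega_L\) with \(C(f^2\sigma)=fC(\sigma)\).

A \emph{model} of \(L\) is a normal projective \(\kappa\)-variety \(W\) with function field \(L\). We view the canonical sheaf \(\omega_W\), and its twists by Cartier divisors, as subsheaves of the constant sheaf \(\omega_L\). The operator \(C\) preserves \(\omega_W\), and on it agrees with the Grothendieck trace of Frobenius.

An \emph{alteration} \(h:Z\to W\) is a surjective, generically finite morphism from a normal projective variety; it need not be separable. Its Grothendieck trace \(\Tr:h_*\omega_Z\to\omega_W\) is nonzero and commutes with \(C\); see Section 2 of \cite{bst}.

\begin{theorem}[See Section 2 of \cite{bst} and Section 4 of \cite{st}]\label{tau}
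Among the nonzero coherent subsheaves of \(\omega_W\) preserved by \(C\), there is a smallest one. It is called the \emph{parameter test module}, and we denote it by \(\tau_W\).
\end{theorem}

\begin{lemma}\label{taufacts}
Let \(W\) be a model of \(L\).
\begin{enumerate}
\item We have \(C(\tau_W)=\tau_W\).
\item If \(\mu:W'\to W\) is a birational morphism of models, then \(\tau_W\cdot\OO_{W'}\subseteq\tau_{W'}\).
\item If \(h:Z\to W\) is an alteration, then \(\tau_W\subseteq\Tr(h_*\omega_Z)\).
\end{enumerate}
\end{lemma}
\begin{proof}
Each of \(C(\tau_W)\), \(\mu_*\tau_{W'}\) and \(\Tr(h_*\omega_Z)\) is a nonzero coherent subsheaf of \(\omega_W\) preserved by \(C\). Hence each contains \(\tau_W\).
\end{proof}

\subsection{Frobenius stable sections}

\begin{defn}[Schwede \cite{schwede}]
For a Cartier divisor \(A\) on a model \(W\), put
\[S^0(W,A):=\bigcap_{j\geq0}C^j\bigl(H^0(W,\tau_W(2^jA))\bigr)\subseteq H^0(W,\tau_W(A)).\]
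\end{defn}

\begin{lemma}\label{stable}
Let \(W\) be a model of \(L\).
\begin{enumerate}
\item There is a very ample divisor \(A_0\) such that \(S^0(W,A)=H^0(W,\tau_W(A))\) whenever \(A-A_0\) is nef.
\item If \(A\) is ample and \(h:Z\to W\) is an alteration, then every element of \(S^0(W,A)\) is the trace of an element of \(H^0(Z,\omega_Z(h^*A))\).
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let \(\mathcal N\) be the kernel of the surjection \(C:\mathrm{Fr}_*\tau_W\to\tau_W\). By Fujita's vanishing theorem \cite{fujita}, there is a very ample \(A_0\) with \(H^1(W,\mathcal N(A))=0\) whenever \(A-A_0\) is nef. For such an \(A\), every \(2^jA-A_0\) is nef as well. Therefore
\[C:H^0(W,\tau_W(2^{j+1}A))\to H^0(W,\tau_W(2^jA))\]
is surjective for all \(j\geq0\).

For (2), Serre vanishing and Lemma~\ref{taufacts}(3) show that, for \(j\gg0\), every section of \(\tau_W(2^jA)\) is the trace of a section \(\sigma_j\) of \(\omega_Z(2^jh^*A)\). So an element of \(S^0(W,A)\) has the form \(C^j(\Tr\sigma_j)=\Tr(C^j\sigma_j)\), and \(C^j\sigma_j\) is a section of \(\omega_Z(h^*A)\).
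\end{proof}

\subsection{The Cartier operator of a hypersurface}\label{hypcartier}

Let \(S=\kappa[z_0,\dots,z_{n+1}]\), and write \(\partial_i=\partial/\partial z_i\). For an ideal \(J\), let \(J^{[2]}\) be the ideal generated by the squares of its elements. Each \(g\in S\) can be written uniquely as \(g=\sum_Ig_I^2z^I\), where \(z^I\) runs over the squarefree monomials. Let \(\Psi(g)\) be the \(g_I\) belonging to \(z^I=z_0\cdots z_{n+1}\). Then \(\Psi\) is additive, \(\Psi(f^2g)=f\Psi(g)\), and \(\Psi(gS)\) is the ideal generated by all of the \(g_I\). In particular,
\begin{equation}\label{psi}
g,\ \partial_ig\in\Psi(gS)^{[2]},\qquad\text{and}\qquad\Psi(J^{[2]})\subseteq J\ \text{ for every ideal }J.
\end{equation}

\begin{notn}\label{hypnotn}
Let \(F\in S\) be irreducible and homogeneous of degree \(d_0\geq2\). Put
\[R=S/(F),\qquad X_0=\operatorname{Proj}R,\qquad L=\kappa(X_0),\qquad\nu=d_0-n-2.\]
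Let \(R_*=\bigoplus_{m\in\mathbb Z}R_{*,m}\) be the ring obtained by inverting all nonzero homogeneous elements of \(R\). The formula \(\Phi(g)=\Psi(Fg)\) defines an additive map \(\Phi:R\to R\) with \(\Phi(f^2g)=f\Phi(g)\). We use this rule to extend \(\Phi\) to \(\Frac R\).
\end{notn}

The map \(\Phi\) sends \(R_{*,\nu+2m}\) to \(R_{*,\nu+m}\), and it kills \(R_{*,\nu+m}\) for odd \(m\). Let \(\Omega\) be the standard generator of \(\omega_{\PP^{n+1}}(n+2)\). Then \(g\mapsto\operatorname{Res}(g\Omega/F)\) identifies \(R_{*,\nu}\) with \(\omega_L\). Under this identification \(\Phi\) becomes \(C\), because \(C\) commutes with residues and
\[C(g\Omega/F)=C(Fg\,\Omega/F^2)=\Psi(Fg)\,\Omega/F.\]
The image of \(\Phi:R_*\to R_*\) is an ideal containing a nonzero homogeneous element, so this map is surjective.

\section{Mild hypersurfaces}\label{mildsec}

\subsection{Definition of mildness}

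For \(p\in\kappa^{n+2}\), let \(\mm_p\subseteq S\) be the corresponding maximal ideal.

\begin{defn}
A homogeneous polynomial \(F\in S\) of degree at least two is \emph{mild} if, for every \(p\neq0\) with \(F(p)=0\), there is an \(i\) such that
\[F\cdot\partial_iF\notin\mm_p^{[2]}.\]
\end{defn}

\begin{remark}\label{mildrem}
This strengthens Fedder's criterion for \(F\)-purity \cite{fedder}, which asks only that \(F\notin\mm_p^{[2]}\). The equation of a smooth hypersurface is mild. A mild polynomial is irreducible: if \(F=F_1F_2\) with both factors nonconstant, then they have a common zero \(p\neq0\), and
\[F\partial_iF=F_1^2F_2\partial_iF_2+F_2^2F_1\partial_iF_1\in\mm_p^{[2]}.\]
\end{remark}

\subsection{Subadditivity}

On a regular ring, the next inclusion is a simple case of the subadditivity of test ideals \cite{hy}. The reason for our definition is that it persists on mild hypersurfaces.

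\begin{prop}\label{subadd}
Let \(F\) be mild, and use Notation~\ref{hypnotn}. For every variable \(z_i\), every \(R[1/z_i]\)-submodule \(\mathfrak b\subseteq\Frac R\) and every \(t\geq0\), we have
\[\mathfrak b\subseteq\Phi^t(\mathfrak b)^{2^t},\]
where the right hand side is an ordinary power.
\end{prop}
\begin{proof}
Put \(\mathfrak c=\sum_j\Psi(F\partial_jF\cdot S)\). By \eqref{psi} and mildness, \(\mathfrak c\) is not contained in \(\mm_p\) for any zero \(p\neq0\) of \(F\). So \(\mathfrak c\) generates the unit ideal of \(R[1/z_i]\).

Let \(g\in S\), and put \(J=\Psi(FgS)\). The Leibniz rule gives
\[(Fg)\,\partial_j(Fg)=g^2\cdot F\partial_jF+F^2\cdot g\partial_jg.\]
By \eqref{psi}, the left hand side lies in \(J^{[2]}J^{[2]}=(J^2)^{[2]}\). Multiply the identity by an arbitrary \(f\in S\) and apply \(\Psi\). We obtain
\[g\cdot\Psi(fF\partial_jF)\in J^2+(F).\]
Hence \(g\mathfrak c\subseteq J^2+(F)\). The image of \(J\) in \(R\) is \(\Phi(gR)\), and so
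\[g\in\Phi(gR[1/z_i])^2.\]
Multiplying \(g\) by a square \(u^2\) multiplies both sides by \(u^2\). The same statement therefore holds for all \(g\in\Frac R\), which proves \(\mathfrak b\subseteq\Phi(\mathfrak b)^2\). Since \(\Phi(\mathfrak b)\) is again an \(R[1/z_i]\)-module, we may iterate.
\end{proof}

\subsection{Mild Frobenius twists}

\begin{notn}\label{twistnotn}
Let \(q=2^t\) with \(t\geq1\), and let \(r+s=n+2\) with \(r\geq0\). Rename the variables of \(S\) as \(x_1,\dots,x_s,y_1,\dots,y_r\), and put
\[S':=\kappa[x_1,\dots,x_s,y_1^q,\dots,y_r^q]\subseteq S.\]
\end{notn}

\begin{prop}\label{existence}
Let \(e\geq1\) satisfy \(\binom{2e}{e}\geq n+2\), and let \(s=\min(4e+1,n+2)\). If \(d_0>e\) and \(d_0\equiv e\pmod q\), then \(S'\) contains a mild polynomial of degree \(d_0\).
\end{prop}
\begin{proof}
If \(s=n+2\), then \(S'=S\) and we take the equation of a smooth hypersurface. So assume \(s=4e+1\).

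Let \(\Lambda=\kappa[\xi_1,\dots,\xi_s]/(\xi_1^2,\dots,\xi_s^2)\). As the characteristic is two, both the derivations \(\partial/\partial\xi_i\) and the linear changes of the variables \(\xi_i\) act on \(\Lambda\). Consider the closed cone
\[\mathcal B:=\{f\in\Lambda\mid f\cdot\partial f/\partial\xi_i=0\text{ for all }i\}.\]
It is invariant under linear changes of variables.

Put \(\xi'=(\xi_1,\dots,\xi_{2e})\) and \(\xi''=(\xi_{2e+1},\dots,\xi_{4e})\). Let \(V\) be the space of polynomials
\[f=G(\xi')+G(\xi''),\]
where \(G\) is a linear combination of squarefree monomials of degree \(e\). Thus \(\dim V=\binom{2e}e\geq n+2\). If \(G\neq0\), choose \(i\leq2e\) with \(\partial G/\partial\xi_i\neq0\). The part of \(f\cdot\partial f/\partial\xi_i\) of degree \(e\) in \(\xi''\) is \((\partial G/\partial\xi_i)(\xi')\,G(\xi'')\), which is nonzero in \(\Lambda\). So
\begin{equation}\label{Vgood}
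\text{for }0\neq f\in V,\text{ there is }i\leq4e\text{ with }f\cdot\partial f/\partial\xi_i\neq0\text{ in }\Lambda.
\end{equation}

For \(0\neq p=(\alpha,\beta)\in\kappa^s\times\kappa^r\), define \(\ev_p:S\to\Lambda\) by \(\ev_p(F)=F(\alpha+\xi,\beta)\). This ring homomorphism kills \(\mm_p^{[2]}\) and carries \(\partial/\partial x_i\) to \(\partial/\partial\xi_i\). It thus suffices to find \(F\in S'_{d_0}\) which lies in none of the closed cones
\[\mathcal B_p:=\{F\in S'_{d_0}\mid\ev_p(F)\in\mathcal B\}.\]

We claim that each \(\mathcal B_p\) has codimension at least \(n+2\). For this, it is enough to give a linear subspace of \(S'_{d_0}\), isomorphic to \(V\), which meets \(\mathcal B_p\) only in \(0\).
\begin{enumerate}
\item If \(\alpha=0\), choose \(j\) with \(\beta_j\neq0\), and take the polynomials \(y_j^{d_0-e}f(x)\) for \(f\in V\). They lie in \(S'\) because \(q\) divides \(d_0-e\). Their images under \(\ev_p\) are \(\beta_j^{d_0-e}f\), so \eqref{Vgood} applies.
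\item If \(\alpha\neq0\), we may assume \(\alpha=(0,\dots,0,1)\) after a linear change of the \(x_i\). Take the polynomials \(x_s^{d_0-e}f(x)\) for \(f\in V\). Their images are \(uf\), where \(u=(1+\xi_s)^{d_0-e}\) is a unit not involving \(\xi_1,\dots,\xi_{4e}\). Again \eqref{Vgood} applies.
\end{enumerate}

Finally, \(\mathcal B_p\) depends only on the image of \(p\) in \(\PP^{n+1}\), since \(F\) is homogeneous and \(\mathcal B\) is invariant under rescaling the \(\xi_i\). The closed set \(\{([p],F)\mid F\in\mathcal B_p\}\) therefore has dimension less than \(\dim S'_{d_0}\), and a general \(F\) lies outside its projection.
\end{proof}

\section{Fibrations in characteristic two}\label{chartwosec}

Throughout this section we use Notations~\ref{hypnotn} and~\ref{twistnotn}, and we fix a mild polynomial \(F\in S'\) of degree \(d_0\). We put
\[\delta_0:=1+\Bigl(1-\frac1q\Bigr)(d_0-s).\]

\subsection{A differential operator of negative degree}

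\begin{construction}
The ring \(S\) is free over \(S'\), with basis the monomials \(y^\beta\) for \(0\leq\beta_i<q\). Let \(D(g)\in S'\) be the coefficient of \(w:=(y_1\cdots y_r)^{q-1}\) in \(g\). Since \(D\) is \(S'\)-linear and \(F\in S'\), it induces a map \(D:R\to R\). We have \(D(u^qg)=u^qD(g)\) for all \(u\in R\), and we use this rule to extend \(D\) to \(R_*\).

The operator \(D\) preserves each \(R[1/z_i]\), and it is homogeneous of degree \(-(q-1)r\). It is nonzero because \(D(w)=1\).
\end{construction}

\begin{lemma}\label{adjoint}
For \(f,g\in R_*\), we have \(\Phi^t(f\cdot Dg)=\Phi^t(g\cdot Df)\).
\end{lemma}
\begin{proof}
Clearing denominators with \(q\)th powers, we may assume that \(f,g\in S\). The map \(\Psi^t\) kills every monomial having an exponent not congruent to \(-1\) modulo \(q\). Hence \(\Psi^t(h)=\Psi^t(w\,Dh)\) for all \(h\in S\). Since \(\Phi^t(h)=\Psi^t(F^{q-1}h)\) and \(F\in S'\), it follows that \(\Phi^t(h)=\Phi^t(w\,Dh)\). Now \(D(f\cdot Dg)=Df\cdot Dg\) is symmetric in \(f\) and \(g\).
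\end{proof}

\subsection{Pluricanonical forms on the generic fiber}

\begin{defn}\label{adapted}
Let \(\kappa\subseteq M\subseteq L\) be a subfield over which \(L\) has transcendence degree \(k\geq1\). A model \(W\) of \(L\) is \emph{adapted} to \(M\) if the rational map \(W\dashrightarrow X_0\) is a morphism, and the inclusion \(M\subseteq L\) comes from a morphism \(W\to B_0\) to a model of \(M\).

We write \(H\) for the pullback to \(W\) of a hyperplane section of \(X_0\), and \(W_M\) for the generic fiber of \(W\to B_0\). We write \(X_M\) for the image of \(W_M\) in \(\PP^{n+1}_M\). It is a \(k\)-dimensional \(M\)-variety with function field \(L\), and does not depend on \(W\).
\end{defn}

Adapted models exist: normalize the graph of \(X_0\dashrightarrow B_0\).

\begin{warn}
We do not assume that \(L/M\) is separable. This matters, because a fibration in characteristic zero may become inseparable on reduction.
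\end{warn}

\begin{theorem}\label{positivity}
Put
\[a:=(q-1)(d_0-s)-q(k+1)=q(\delta_0-k-2).\]
There are a model \(W\) adapted to \(M\) and an invertible subsheaf \(\mathcal E\subseteq\tau_W\) such that
\[H^0\bigl(W_M,\mathcal E^{\otimes q}(-aH)\bigr)\neq0.\]
\end{theorem}

\begin{remark}
The first step below is a variant of the Frobenius argument for Fujita-type global generation; see Smith \cite{smith}, Keeler \cite{keeler} and Schwede \cite{schwede}. That argument alone would give \(a=-q(k+1)\). The gain comes from \(D\).
\end{remark}

\begin{proof}
Start with any adapted model \(W\), and let \(\tau\) be the restriction of \(\tau_W\) to \(W_M\). Let \(U_i\subseteq W_M\) be the open set where \(z_i\neq0\). Recall that \(\tau(U_i)\subseteq\omega_L=R_{*,\nu}\). We put
\[\ft^{(i)}:=\bigoplus_{m\in\mathbb Z}\tau(U_i)\,z_i^m\subseteq R_*.\]
This is an \(R[1/z_i]\)-module. It is preserved by \(\Phi\), since \(\Phi(\sigma z_i^{2m})=C(\sigma)z_i^m\) and \(\Phi(\sigma z_i^{2m+1})=0\) for \(\sigma\in\tau(U_i)\). For \(m\geq0\), put
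\[\ft_m:=H^0(W_M,\tau(mH))=R_{*,\nu+m}\cap\bigcap_i\ft^{(i)}.\]
Then \(\ft:=\bigoplus_{m\geq0}\ft_m\) is an \(R\)-module preserved by \(\Phi\). It is nonzero because \(W_M\to X_M\) is birational.

\smallskip\noindent\emph{Step 1: there are \(m\leq q(k+1)\) and \(h\in\ft_m\) with \(Dh\neq0\).}
Choose linear forms \(\ell_0,\dots,\ell_k\) over \(M\) with no common zero on \(X_M\). They define a proper morphism \(W_M\to\PP^k_M\), so \(\ft\) is a finitely generated graded module over \(M[\ell_0,\dots,\ell_k]\). Say it is generated by the \(\ft_m\) with \(m\leq c\). Fix a power \(Q=2^j>c\). For \(u,g\in R_*\) we have
\begin{equation}\label{linearity}
D\Phi^j(u^{qQ}g)=u^q\,D\Phi^j(g).
\end{equation}

The operator \(D\Phi^j\) is nonzero on \(R_*\), because \(\Phi\) is surjective and \(D\neq0\). As \(\ft\) is a nonzero graded \(R\)-submodule of \(R_*\), every \(g\in R_*\) satisfies \(u^{qQ}g\in\ft\) for some nonzero homogeneous \(u\in R\). By \eqref{linearity}, \(D\Phi^j\) is therefore nonzero on \(\ft\).

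As an abelian group, \(\ft\) is generated by the elements \(u^{qQ}h_0\), where \(u\) is a monomial in the \(\ell_i\) and \(h_0\in\ft_{m_0}\) with \(m_0\leq c+(k+1)qQ\). Using \eqref{linearity} again, one such \(h_0\) has \(D\Phi^j(h_0)\neq0\). Put \(h=\Phi^j(h_0)\). As \(h\neq0\), the number \(m=m_0/Q\) is an integer, and \(h\in\ft_m\). Finally \(m\leq q(k+1)\), because \(c<Q\).

\smallskip\noindent\emph{Step 2: the element \(g:=Dh\) is a twisted \(q\)-canonical form.}
For \(f\in R[1/z_i]\), Lemma~\ref{adjoint} gives
\[\Phi^t(fg)=\Phi^t(h\cdot Df)\in\Phi^t(\ft^{(i)})\subseteq\ft^{(i)}.\]
Applying Proposition~\ref{subadd} to \(\mathfrak b=gR[1/z_i]\), we find that \(g\in(\ft^{(i)})^q\) for every \(i\).

The degree of \(g\) is \(\nu+m-(q-1)r\). Since \(\nu+r=d_0-s\), this equals \(q\nu-a'\), where
\[a':=(q-1)(d_0-s)-m\geq a.\]
Hence \(gz_i^{a'}\in\tau(U_i)^q\) for every \(i\). In other words, \(g\) is a nonzero global section of \(\tau^q(-a'H)\), where \(\tau^q\) is the image of \(\tau^{\otimes q}\) in \(\omega_L^{\otimes q}\).

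\smallskip
To finish, let \(W'\to W\) be the normalized blowup of the fractional ideal \(\tau_W\). It is adapted to \(M\). The sheaf \(\mathcal E:=\tau_W\cdot\OO_{W'}\) is invertible, and lies in \(\tau_{W'}\) by Lemma~\ref{taufacts}(2). On \(W'_M\), the element \(gz_0^{a'-a}\) is a nonzero section of \(\mathcal E^{\otimes q}(-aH)\).
\end{proof}

\subsection{The degree of the generic fiber}

\begin{cor}\label{degree}
For every \(M\) as in Definition~\ref{adapted}, the variety \(X_M\subseteq\PP^{n+1}_M\) has degree at least \(\delta_0\).
\end{cor}
\begin{proof}
Let \(b\) be the degree. Suppose first that \(k=1\), and take \(W\) and \(\mathcal E\) as in Theorem~\ref{positivity}. Then \(W_M\) is a regular curve, namely the normalization of \(X_M\), and \(\omega_W|_{W_M}\) is isomorphic to its dualizing sheaf over \(M\). Computing degrees and Euler characteristics over \(M\), we get
\[(\delta_0-3)b\leq\deg\mathcal E|_{W_M}\leq\deg\omega_{W_M/M}=-2\chi(\OO_{W_M})\leq-2\chi(\OO_{X_M}).\]
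By Macaulay's description of Hilbert polynomials (see \cite{gotzmann}), a one-dimensional projective scheme of degree \(b\) has Hilbert polynomial \(m\mapsto\sum_{i=0}^{b-1}(m+1-i)+c\) with \(c\geq0\). Setting \(m=0\) gives \(-2\chi(\OO_{X_M})\leq b(b-3)\). Hence \(b\geq\delta_0\).

For general \(k\), choose linear forms \(\ell_0,\dots,\ell_k\) with no common zero on \(X_M\), and put \(u_i=\ell_i/\ell_0\). Then \(b=[L:M(u_1,\dots,u_k)]\). Let \(M'=M(u_1,\dots,u_{k-1})\). The curve \(X_{M'}\) lies in the base change of \(X_M\) to \(M'\), and it satisfies \(\ell_i=u_i\ell_0\) for \(0<i<k\). So \(\ell_0\) and \(\ell_k\) have no common zero on it, and its degree is \([L:M'(u_k)]=b\). The first case now applies.
\end{proof}

\section{Lifting pluricanonical forms}\label{liftsec}

We now pass to characteristic zero. For curve fibrations, Chen--Church--Ji--Stapleton \cite{ccjs} do this using the constancy of the arithmetic genus. In higher relative dimension we need an extension theorem instead.

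\subsection{Setup}\label{setup}

Let \(T\) be a complete discrete valuation ring with residue field \(\kappa\), whose fraction field \(\KK\) has characteristic zero. Let \(\XX\subseteq\PP^{n+1}_T\) be a flat family of hypersurfaces with smooth generic fiber \(X\). Suppose that \(X_0\) is a component of multiplicity one of the special fiber.

Then \(\XX\) is smooth over \(T\) at the generic point of \(X_0\). Its local ring \(\OO_v\) there is a discrete valuation ring, with fraction field \(\KK(X)\) and residue field \(L=\kappa(X_0)\).

\begin{notn}
For an additive subgroup \(U\subseteq\KK(X)\), we write \(\overline U\) for the image of \(U\cap\OO_v\) in \(L\).

We fix a generator \(\theta\) of \(\Omega^n_{\OO_v/T}\), with reduction \(\bar\theta\in\omega_L\), and use \(\theta\) and \(\bar\theta\) to identify rational \(n\)-forms with rational functions. In particular, \(K_{X'}\) means \(\operatorname{div}\theta\) on any smooth projective model \(X'\) of \(X\). All spaces of sections below are thereby subspaces of \(\KK(X)\) or of \(L\).
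\end{notn}

\subsection{Lifting adjoint forms}

\begin{theorem}[Bhatt, Theorem 1.2(1) of \cite{bhatt}]\label{bhatt}
Let \(\YY\) be an integral scheme which is proper and flat over \(T\), and let \(\LL\) be a big and semiample line bundle on \(\YY\). There is a finite surjective morphism \(\YY'\to\YY\) such that pullback to \(\YY'\) kills the torsion submodule of \(H^*(\YY,\LL^{-1})\).
\end{theorem}

The use of this theorem to lift sections is due to Bhatt--Ma--Patakfalvi--Schwede--Tucker--Waldron--Witaszek \cite{bmpstww} and Takamatsu--Yoshikawa \cite{ty}. We need the following birational version of their argument, which has no hypothesis on singularities.

\begin{prop}\label{lift}
Let \(W\) be a model of \(L\), and \(A\) a very ample Cartier divisor on \(W\). Let \(X'\) be a smooth projective model of \(X\) over \(\KK\), and \(\Delta\) a divisor on \(X'\). If
\[H^0(W,A)\subseteq\overline{H^0(X',\Delta)},\]
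then
\[S^0(W,A)\subseteq\overline{H^0(X',K_{X'}+\Delta)}.\]
\end{prop}
\begin{proof}
Lift a basis of \(H^0(W,A)\) to elements \(u_0,\dots,u_l\in H^0(X',\Delta)\cap\OO_v\). Passing to a higher smooth model and pulling back \(\Delta\) changes neither of the two spaces of sections on \(X'\). So we may assume that \(X'\to X\) and \((u_0:\dots:u_l):X'\to\PP^l_{\KK}\) are morphisms. Choose an embedding \(X'\subseteq\PP^{l'}_{\KK}\), and let \(\YY\) be the closure of \(X'\) in
\[\XX\times_T\PP^l_T\times_T\PP^{l'}_T.\]
Then \(\YY\) is integral, projective and flat over \(T\), with generic fiber \(X'\).

The morphism \(\YY\to\XX\) is proper and birational, hence an isomorphism over \(\Spec\OO_v\). Let \(Z_0\subseteq\YY\) be the strict transform of \(X_0\). The projection to \(\PP^l_T\) maps \(Z_0\) birationally onto \(W\), embedded by \(|A|\). The fractional ideal \(\LL:=\sum_i\OO_{\YY}u_i\) is isomorphic to the pullback of \(\OO_{\PP^l}(1)\). It restricts on \(Z_0\) to the pullback of \(\OO_W(A)\), and on \(X'\) to a subsheaf of \(\OO_{X'}(\Delta)\). The image of \(\YY\) in \(\PP^l_T\) is flat over \(T\) and contains \(W\), so it has relative dimension \(n\). Thus \(\LL\) is big and semiample.

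Take \(\YY'\to\YY\) as in Theorem~\ref{bhatt}. Choose an integral closed subscheme of \(\YY'\) mapping onto \(Z_0\), and let \(Z\) be its normalization. The induced morphism \(h:Z\to W\) is an alteration, and the pullback of \(\LL\) to \(Z\) is \(\OO_Z(h^*A)\).

Now let \(\sigma\in S^0(W,A)\). By Lemma~\ref{stable}(2), we have \(\sigma=\Tr\sigma'\) for some \(\sigma'\in H^0(Z,\omega_Z(h^*A))\). Serre duality on \(Z\) gives a \(T\)-linear map
\[\lambda:H^n(\YY,\LL^{-1})\longrightarrow H^n(Z,\OO_Z(-h^*A))\xrightarrow{\ \sigma'\ }\kappa.\]
Since \(Z\to\YY\) factors through \(\YY'\), the map \(\lambda\) kills all torsion. It therefore factors through a finite free \(T\)-module, and lifts to a \(T\)-linear map \(\tilde\lambda:H^n(\YY,\LL^{-1})\to T\).

We have \(H^n(\YY,\LL^{-1})\otimes_T\kappa=H^n(\YY_\kappa,\LL^{-1})\), as \(n\) is the top degree. So Grothendieck duality in top degree, which needs no Cohen--Macaulay hypothesis, gives
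\begin{align*}
\Hom_T(H^n(\YY,\LL^{-1}),T)&=H^0(\YY,\omega_{\YY/T}\otimes\LL),\\
\Hom_T(H^n(\YY,\LL^{-1}),\kappa)&=H^0(\YY_\kappa,\omega_{\YY_\kappa/\kappa}\otimes\LL).
\end{align*}
Here \(\omega\) denotes the cohomology sheaf in degree \(-n\) of the relative dualizing complex. Reduction on the left corresponds to the base change map on the right, and over the smooth locus that map is restriction of \(n\)-forms.

Under the second identification, \(\lambda\) is the trace of \(\sigma'\) along the finite morphism \(Z\to\YY_\kappa\). Its value at the generic point of \(Z_0\) is \(\Tr\sigma'=\sigma\). Hence \(\tilde\lambda\) is a section of \(\omega_{\YY/T}\otimes\LL\) which lies in \(\OO_v\theta\) and reduces to \(\sigma\). Its restriction to \(X'\) belongs to \(H^0(X',K_{X'}+\Delta)\), as required.
\end{proof}

\subsection{The volume inequality}

Let \(X\dashrightarrow B\) be a rational fibration of relative dimension \(k\), defined over \(\KK\). Resolve it to a morphism \(X'\to B\) of smooth projective varieties, and let \(Y\) be the generic fiber. Then \(Y\) is smooth and projective over \(\KK(B)\), and \(K_{X'}|_Y\sim K_Y\). Put
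\[M:=\overline{\KK(B)}\subseteq L.\]

Consider a nontrivial linear or polynomial relation over \(\KK(B)\) among elements of \(\OO_v\). After dividing it by a coefficient of least valuation, we may reduce it to a nontrivial relation over \(M\). This has two consequences. First, if \(U\subseteq\KK(X)\) is a vector space over \(\KK(B)\), then \(\overline U\) is a vector space over \(M\), and
\begin{equation}\label{dimineq}
\dim_M\overline U\leq\dim_{\KK(B)}U.
\end{equation}
Second, \(L/M\) has transcendence degree at most \(k\). In the same way, \(M/\kappa\) has transcendence degree at most \(n-k\). These two numbers add up to \(n\), so \(L/M\) has transcendence degree exactly \(k\).

\begin{theorem}\label{volume}
Let \(W\) be a model of \(L\) adapted to \(M\), and let \(\mathcal E\subseteq\tau_W\) be an invertible subsheaf. Suppose that \(H^0(W_M,\mathcal E^{\otimes q}(-aH))\neq0\) for some positive integers \(q\) and \(a\). Then
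\[\vol(Y)\geq(a/q)^k\deg X_M.\]
\end{theorem}

The induction in the proof is that of Siu \cite{siu}, arranged periodically as in P\u{a}un \cite{paun}.

\begin{proof}
Write \(\mathcal E=\OO_W(E)\bar\theta\) for a Cartier divisor \(E\), and take \(A_0\) as in Lemma~\ref{stable}(1). For a divisor \(\Delta\) on \(X'\) and a Cartier divisor \(A\) on \(W\), say that \(\Delta\) \emph{dominates} \(A\) if
\[H^0(W_M,A)\subseteq\overline{H^0(Y,\Delta)}.\]
Every \(A\) is dominated by some \(\Delta\): lift an \(M\)-basis of the left hand side to \(\OO_v\), and let \(\Delta\) bound the poles of the lifts.

\smallskip\noindent\emph{Step 1: if \(\Delta\) dominates \(A\) and \(A-A_0\) is base point free, then \(K_{X'}+\Delta\) dominates \(A+E\).}
Let \(\Gamma\) be the pullback to \(W\) of a very ample divisor on \(B_0\), and let \(b\geq0\). The divisor \(A+b\Gamma\) is very ample, and \(H^0(W,A+b\Gamma)\) is a finite-dimensional \(\kappa\)-subspace of \(H^0(W_M,A)\). Lift a basis of it to \(H^0(Y,\Delta)\cap\OO_v\). These finitely many lifts lie in \(H^0(X',\Delta+\Delta')\), for some divisor \(\Delta'\) with no component dominating \(B\). Thus
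\[H^0(W,A+b\Gamma)\subseteq\overline{H^0(X',\Delta+\Delta')}.\]
By Lemma~\ref{stable}(1) and Proposition~\ref{lift},
\begin{align*}
H^0(W,A+E+b\Gamma)&\subseteq H^0(W,\tau_W(A+b\Gamma))=S^0(W,A+b\Gamma)\\
&\subseteq\overline{H^0(X',K_{X'}+\Delta+\Delta')}\subseteq\overline{H^0(Y,K_{X'}+\Delta)}.
\end{align*}
For \(b\gg0\), the pushforward of \(\OO_W(A+E+b\Gamma)\) to \(B_0\) is globally generated. The first space in this chain then spans \(H^0(W_M,A+E)\) over \(M\). The last space is an \(M\)-vector space, so Step 1 follows.

\smallskip\noindent\emph{Step 2: iteration.}
Fix \(A\) so ample that \(A+iE-A_0\) is base point free for \(0\leq i<q\), and fix \(\Delta_0\) dominating \(A\). By hypothesis, there is \(\gamma\in L^\times\) with \(\gamma\cdot\OO(aH)\subseteq\OO(qE)\) on \(W_M\). Lift it to \(\tilde\gamma\in\OO_v^\times\), and put
\[\Delta_m:=\Delta_0+m(qK_{X'}+\operatorname{div}\tilde\gamma).\]
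We claim that \(\Delta_m\) dominates \(A+maH\) for all \(m\geq0\). Suppose that this holds for \(m\). As \(H\) is base point free, so is \(A+maH+iE-A_0\) for \(0\leq i<q\). Applying Step 1 \(q\) times, we find that \(\Delta_m+qK_{X'}\) dominates \(A+maH+qE\). Consequently
\[\gamma\cdot H^0(W_M,A+(m+1)aH)\subseteq\overline{H^0(Y,\Delta_m+qK_{X'})}.\]
Dividing by \(\gamma\) proves the claim for \(m+1\).

\smallskip\noindent\emph{Step 3: counting sections.}
By Step 2 and \eqref{dimineq},
\[h^0(Y,\Delta_0+mqK_Y)\geq h^0(W_M,A+maH)\geq h^0(X_M,\OO(ma)).\]
The right hand side is \((ma)^k\deg X_M/k!+O(m^{k-1})\). The left hand side is at most \(h^0(Y,mqK_Y)+O(m^{k-1})\), because \(\Delta_0\) is fixed. Divide by \((mq)^k/k!\) and let \(m\to\infty\).
\end{proof}

\section{Fibrations of complex hypersurfaces}\label{finalsec}

\subsection{The more precise bound}

\begin{theorem}\label{precise}
Let \(X\subseteq\PP^{n+1}_{\CC}\) be a very general hypersurface of degree \(d\). Choose an integer \(e\geq1\) with \(\binom{2e}e\geq n+2\), a power \(q\geq2\) of \(2\), and an integer \(d_0\) with
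\[e<d_0\leq d,\qquad d_0\equiv e\pmod q.\]
Put \(s=\min(4e+1,n+2)\) and \(\delta_0=1+(1-1/q)(d_0-s)\). Then the fiber \(Y\) of any rational fibration of relative dimension \(k<\delta_0-2\) on \(X\) satisfies
\[\vol(Y)\geq\delta_0(\delta_0-k-2)^k>0.\]
\end{theorem}
\begin{proof}
By Proposition~\ref{existence}, there is a mild \(F\in S'\) of degree \(d_0\). It is irreducible by Remark~\ref{mildrem}, so \(X_0=\{F=0\}\) is a component of multiplicity one of \(\{z_0^{d-d_0}F=0\}\).

Let \(T_0\) be the ring of Witt vectors of \(\kappa\). Each residue class in \(T_0\) is uncountable. We can therefore lift \(z_0^{d-d_0}F\) to a form of degree \(d\) over \(T_0\) whose coefficients are algebraically independent over \(\mathbb Q\). An algebraic closure of \(\Frac T_0\) has characteristic zero and the cardinality of the continuum. Hence it admits a field isomorphism with \(\CC\) which carries this lift to the equation of \(X\).

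Under this isomorphism, the given fibration is defined over a finite extension \(\KK\) of \(\Frac T_0\). The ring of integers \(T\) of \(\KK\) is a complete discrete valuation ring with residue field \(\kappa\), so we are in the situation of Section~\ref{setup}. Let \(M=\overline{\KK(B)}\).

Theorem~\ref{positivity} verifies the hypothesis of Theorem~\ref{volume}, with \(a=q(\delta_0-k-2)>0\). Corollary~\ref{degree} gives \(\deg X_M\geq\delta_0\). This proves the bound for the generic fiber. Plurigenera are unchanged by field extension and are upper semicontinuous in smooth projective families, so the bound holds for the general fiber too.
\end{proof}

\begin{remark}
The proof applies to any smooth hypersurface whose reduction is \(\{z_0^{d-d_0}F=0\}\). In particular, the conclusion holds for a Zariski dense set of hypersurfaces defined over number fields.
\end{remark}

\begin{exmp}
Take \(d=d_0=100\), \(q=2\) and \(e=22\). Then \(\binom{44}{22}>2.1\cdot10^{12}\) and \(\delta_0\geq13/2\), which gives the example in the introduction. At the other extreme, if \(e\) is chosen minimal and \(d-e\geq2\) is a power of \(2\), we may take \(d_0=d\) and \(q=d-e\). Then \(\delta_0\geq d-s\), so for these degrees the error term is only \(O(\log n)\).
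\end{exmp}

\subsection{The proof of Theorem~\ref{main}}

It remains to choose the parameters. Since \(\delta>k+2\geq3\) and \(n\geq2\), we have \(d-4\sqrt d>5\), and so \(d>25\).

Let \(e\) be the least integer with \(\binom{2e}e\geq n+2\); then \(e\geq2\). We have \(\binom{2j}j\geq2\cdot3^{j-1}\) for \(j\geq1\), so
\[2\cdot3^{e-2}\leq\binom{2e-2}{e-1}<n+2\leq2n.\]
Thus \(e<2+\log n\) and \(s<9+4\log n\).

Let \(q\) be the largest power of \(2\) not exceeding \(\sqrt{2d}\). Then \(\sqrt{d/2}<q\leq\sqrt{2d}\), and hence
\[q+\frac dq\leq\frac3{\sqrt2}\sqrt d<2.2\sqrt d.\]
Let \(d_0\) be the largest integer at most \(d\) which is congruent to \(e\) modulo \(q\). Then \(d_0\geq d-q+1>3+4\log n>e\). Moreover,
\[\delta_0=1+d_0-s-\frac{d_0-s}q\geq d+2-s-q-\frac dq>d-2.2\sqrt d-4\log n-7>\delta,\]
where the last inequality uses \(\sqrt d>5\). The function \(x(x-k-2)^k\) is increasing for \(x>k+2\), so Theorem~\ref{main} follows from Theorem~\ref{precise}.\qed

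\subsection{Deducing the corollaries}

The inequality in Corollary~\ref{cordim} is the contrapositive of the first assertion of Theorem~\ref{main}. For \(d\leq n+1\), Example~\ref{linear} provides a Fano, hence rationally connected, fiber of dimension \(d-1\), and a fiber of dimension \(d-2\) with trivial canonical bundle. Since \(\delta/d\to1\) as \(d/\log n\to\infty\), the asymptotic statements follow.

For Corollary~\ref{corgenus}, let \(1\leq k\leq n\) with \(k<\delta-2\). By Theorem~\ref{main} and Example~\ref{linear}, the least volume of a \(k\)-dimensional fiber lies between \(\delta(\delta-k-2)^k\) and \(d(d-k-2)^k\). For fixed \(k\), both are asymptotic to \(d^{k+1}\). A curve of genus \(g\geq2\) has volume \(2g-2\), so the case \(k=1\) gives the stated bounds on the fibering genus.\qed

\end{document}
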